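# Exponential escape in Littlewood's problem with a vanishing leading coefficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the Duffing equation $\ddot x+a(t)x^N+\sum_{j<N}p_j(t)x^j=0$ with $N\ge3$ odd and smooth periodic coefficients. All solutions are known to be bounded when $a>0$. We treat the case where $a\ge0$ has zeros of finite order. Under a condition on the lower order terms, whose exponent is sharp, the main result is that a set of initial conditions of density one at infinity escapes exponentially fast. The logarithm of the action follows a random walk for all time, with a positive drift that depends only on $N$ and the orders of the zeros. This gives explicit analytic counterexamples in Littlewood's boundedness problem. The proof combines a blowup of the zeros, averaging on both sides of them, and a monotonicity formula for the connection problem of an Emden–Fowler equation.

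## 1. Introduction

The subject of this paper is a class of periodically driven superlinear oscillators. A typical member is

$$\ddot x+x^3+(1+\cos t)\,x^7=0. \tag{1}$$

The potential is a convex polynomial in $x$, is analytic in $t$, and grows at least like $x^4$ at every instant. Large solutions oscillate much faster than the coefficient varies, so at high energy (1) is a slow-fast system whose action is an adiabatic invariant. The exception is a short interval around $t=\pi \bmod 2\pi$, where the leading coefficient vanishes and the time scales become comparable. Our aim is to show that these passages drive most large solutions to infinity at an exponential rate.

Littlewood [16] asked when all solutions of a periodically forced superlinear oscillator are bounded. Morris [17] proved boundedness for $\ddot x+2x^3=p(t)$ using Moser's twist theorem [18]. Dieckerhoff and Zehnder [3] proved it for

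$$\ddot x+a(t)x^N+\sum_{j=0}^{N-1}p_j(t)x^j=0,\qquad N\ge 3\text{ odd}, \tag{2}$$

with $a\equiv1$ and $C^\infty$ periodic $p_j$. Every smooth $a>0$ reduces to this case. Laederich and Levi [9] lowered the regularity, and Levi [12] treated a wide class of non-polynomial potentials. Lai [10, 11] has recently found the sharp regularity thresholds for $a\equiv1$. If $a$ takes negative values, some solutions blow up in finite time; see [19] for such indefinite problems. These results do not decide the remaining case, in which $a\ge0$ has zeros.

Unbounded solutions of confining superlinear oscillators are known in two situations. In [15, 13, 24] the restoring force is built piece by piece so as to resonate with a chosen solution. In [14, 23, 10, 11] the force is polynomial, but a coefficient has low regularity. To our knowledge there has been no such example with a polynomial force and smooth coefficients, and none in which the escaping solutions were shown to have positive measure. For a pure power with typical quasi-periodic forcing they have measure zero [22].

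The question also belongs to the study of Fermi acceleration. Pustyl'nikov [21] found an infinite measure of orbits with linearly growing speed for a bouncing ball. Gelfreich, Rom-Kedar and Turaev [6] and Pereira and Turaev [20] argued that a repeated breakdown of an adiabatic invariant should produce a geometric random walk, with positive drift by a convexity argument. Exponential growth on sets of infinite measure has been proved for billiards with moving slits [25, 7], where the dynamics is discontinuous. For the linear oscillator, the effect of a zero of the frequency was computed in [4]. There the frequency does not depend on the amplitude, so the mechanism used below to randomize successive passages is absent.

Our method comes from Kristiansen's study [8] of periodic orbits near a bifurcating slow manifold. That paper blows up the instant at which the fast frequency vanishes and describes the crossing by the connection problem of a limiting equation, the second Painlevé equation. It then averages on both sides, with weights that track the frequency, and obtains a return map with a large twist. We apply this scheme at infinite energy. Two new difficulties arise. Our limiting equation has no known connection formula, so we must prove that the crossing changes the action. We must also iterate the return map infinitely often on a set of large measure.

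**Summary of main results.** In words, we show the following.

- (a) If the leading coefficient has a zero and dominates the crossing, most large solutions grow exponentially, at a universal rate.
- (b) With high probability their action follows a geometric random walk for all time.
- (c) Bounded, oscillatory and slowly escaping solutions coexist with them.
- (d) If a confining lower order term dominates the crossing instead, all solutions can be bounded. We locate the threshold.

**Problem formulation.** We consider (2) with $C^\infty$, $T$-periodic coefficients, under the following assumptions.

- **(A1)** $a\ge0$, $a(0)>0$, and $a$ has $m\ge1$ zeros $t_1<\dots<t_m$ in $(0,T)$, of finite (hence even) orders $k_1,\dots,k_m$.
- **(A2)** For all $i,j$ there is an integer $r_{ij}\ge0$ such that $p_j(t)=O(|t-t_i|^{r_{ij}})$ and
$$\eta_{ij}:=r_{ij}+2-\frac{(k_i+2)(j-1)}{N-1}>0 .$$

Assumption (A2) says that the lower order terms disappear in the blowup. It imposes nothing for $j=0,1$, and at a double zero it imposes nothing for $j<(N+1)/2$. It holds for (1) and for $\ddot x+x+(1+\cos t)x^3=0$, also with an arbitrary smooth periodic forcing.

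## 2. Reduction to a slow-fast system

Put $y=\dot x$, $\mathbb T=\mathbb R/\mathbb Z$, and

$$\beta=\frac1{N+3},\qquad \nu=1-4\beta=\frac{N-1}{N+3}.$$

Consider the orbit of $\ddot x+x^N=0$ that encloses area one. Let $h_0$ be its energy and $\omega_0=(1+\nu)h_0$ its frequency. Parametrize it proportionally to time by $(\operatorname{Cs}\theta,\operatorname{Sn}\theta)$, $\theta\in\mathbb T$, starting on the positive $x$-axis. These functions are real analytic, and $\operatorname{Cs}\operatorname{Sn}$ has mean zero. Wherever $a(t)>0$, set

$$x=a^{-\beta}I^{2\beta}\operatorname{Cs}\theta,\qquad y=a^{\beta}I^{1-2\beta}\operatorname{Sn}\theta,\qquad u=\log I. \tag{3}$$

Then $dx\wedge dy=d\theta\wedge dI$, so the set $\{I\le R\}$ has area $R$. Equation (2) becomes the Hamiltonian system with $K=h+\rho$, where

$$h=h_0a^{2\beta}I^{1+\nu},\qquad \rho=\beta\frac{\dot a}{a}I\operatorname{Cs}\theta\operatorname{Sn}\theta+\sum_{j<N}\frac{p_j}{j+1}\big(a^{-\beta}I^{2\beta}\operatorname{Cs}\theta\big)^{j+1}. \tag{4}$$

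Here $h=y^2/2+ax^{N+1}/(N+1)$. The angle rotates with frequency $\omega_0a^{2\beta}I^\nu$, which is large except near the zeros of $a$.

## 3. Main result

We write $I(t)$ for the action of a solution at time $t$, and we extend the sequences $t_i$ and $k_i$ periodically to all $i\in\mathbb Z$.

**Main result.** *For every odd $N\ge3$ and even $k\ge2$ there is a compactly supported probability law $\mathcal L_{N,k}$ on $\mathbb R$ with positive variance and mean $\chi(N,k)>0$, for which the following holds. Assume (A1) and (A2), and put $\chi=\sum_{i=1}^m\chi(N,k_i)$. Then there are $c,C>0$ such that:*

*1° There is a set $\mathcal E$ of initial conditions at $t=0$ with*
$$\operatorname{area}\big(\{I\le R\}\setminus\mathcal E\big)\le CR^{1-c}\qquad(R\ge1),$$
*such that every solution starting in $\mathcal E$ exists for all $t\ge0$ and satisfies*
$$|x(t)|+|\dot x(t)|\ge e^{ct},\qquad \lim_{n\to\infty}\frac1n\log I(nT)=\chi .$$

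*2° Near infinity at $t=0$ there are canonical coordinates $(\bar I,\bar\theta)$ with $\bar I/I=1+O(I^{-c})$ and the following property. Let $\bar I=R\ge C$ and let $\bar\theta$ be uniformly distributed. The solution can be coupled with independent random variables $X_l\sim\mathcal L_{N,k_l}$ so that, with probability at least $1-CR^{-c}$,*

$$\Big|\log\frac{I(nT)}R-\sum_{l=1}^{mn}X_l\Big|\le CR^{-c}\qquad\text{for all }n\ge0. \tag{5}$$

*3° For every sequence $L_n\ge C$ with $|L_{n+1}-L_n|\le c$ there is a solution with $|\log I(nT)-L_n|\le C$ for all $n\ge0$.*

*The exponent in (A2) is sharp in the following sense.*

*4° Let $a$ satisfy (A1), let $j$ be odd with $3\le j<N$, and suppose that $(k_i+2)(j-1)>2(N-1)$ for all $i$. Then all solutions of $\ddot x+a(t)x^N+x^j=0$ exist and are bounded on $\mathbb R$.*

**Corollary.** *Let $N\ge3$ be odd, let $a\not\equiv0$ be real analytic, let $p_0,p_1$ be smooth, and let all three be $T$-periodic. Then all solutions of*
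$$\ddot x+a(t)x^N+p_1(t)x+p_0(t)=0$$
*exist and are bounded on $\mathbb R$ if and only if $a>0$ everywhere.*

**Remark.** Regarding 1°: the rate per period does not depend on $T$, on the size of $a$, or on the $p_j$. Thus $\ddot x+x^3+\varepsilon(1+\cos t)x^7=p(t)$ has the same rate for every $\varepsilon>0$, although all its solutions are bounded for $\varepsilon=0$. By reversing time, most large solutions also come from infinity.

Regarding 3°: constant sequences give forward bounded solutions of arbitrarily large amplitude, so density one in 1° cannot be improved to all large solutions. Other sequences give oscillatory solutions and arbitrarily slow escape.

Regarding 4°: for $\ddot x+x^j+(1+\cos t)x^N=0$, all solutions are bounded if $N<2j-1$, and most escape if $N>2j-1$. We do not decide the case $N=2j-1$. Some instances of 4° may also follow from the general theorem of [12]; the point here is the exact threshold.

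**Outline.** Section 4 treats the passage through one zero and shows that it increases $\log I$ on average. Section 5 joins the passages into a return map, and Section 6 proves the main result. The averaging lemma is proved in the appendix.

**Notation.** The positive constants $c,C$ depend only on the equation and may change from line to line. A term $O_{C^1}(\cdot)$ satisfies the stated bound together with its first derivatives. Bars denote averaged variables and hats denote blown-up variables.

## 4. Blowup

In this section we fix one zero, drop its index, and translate time so that the zero is at $t=0$. Let $[t_-,t_+]$, with $t_-<0<t_+$, contain no other zero. Write $a=\alpha t^kb(t)$ with $b>0$, $b(0)=1$, and write $p_j=t^{r_j}\tilde p_j(t)$. We embed (2) in the family

$$\ddot x+a_\lambda(t)x^N+\lambda\sum_{j<N}p_j(t)x^j=0,\qquad a_\lambda=\alpha t^kb^\lambda,\quad\lambda\in[0,1], \tag{6}$$

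and use (3) and (4) with the coefficients of (6). For $\lambda=0$ we obtain the Emden–Fowler equation

$$\ddot x+\alpha t^kx^N=0, \tag{7}$$

which we call the *model*. Put

$$q=1+2k\beta,\qquad A=\frac{k+2}{N-1},\qquad\kappa=\frac1{N-1},\qquad w=|t|^qI^\nu .$$

Then $2A+1=q/\nu$. Also $\eta_j\ge\kappa$, since $\eta_j$ is a positive integer multiple of $\kappa$. The quantity $w$ is comparable to the number of oscillations between the times $0$ and $t$.

The blowup

$$t=\epsilon s,\qquad x=\epsilon^{-A}\hat x,\qquad y=\epsilon^{-A-1}\hat y,\qquad I=\epsilon^{-q/\nu}\hat I \tag{8}$$

leaves $\theta$ and $w$ unchanged and transforms (6) into

$$\frac{d^2\hat x}{ds^2}+\alpha s^kb(\epsilon s)^\lambda\hat x^N+\lambda\sum_{j<N}\epsilon^{\eta_j}s^{r_j}\tilde p_j(\epsilon s)\hat x^j=0. \tag{9}$$

On compact sets this is an $O(\epsilon^\kappa)$ perturbation of the model, with all derivatives in $(\hat x,\hat y)$. The model itself is invariant under (8).

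### 4.1. Averaging away from the zero

Let $d=|t|$. We write $f\in S^p$ if $f(u,\theta,t,\lambda)$ is smooth in a region $w\ge w_0$ and, for all $i,j,l,n\ge0$,

$$|\partial_u^i\partial_\theta^j\partial_t^l\partial_\lambda^nf|\le C_{ijln}\,w^p\,d^{-l}\,|t|^{n\kappa}. \tag{10}$$

The constant $w_0$ will be increased finitely many times. The weights $w$ and $d$ change by bounded factors when $u$ changes by a bounded amount. The chain rule and the implicit function theorem therefore give:

- **(S1)** $S^pS^{p'}\subset S^{p+p'}$, and the operators $\partial_u$, $\partial_\theta$, $d\,\partial_t$ preserve $S^p$. If $f\in S^p$ and $f\ge cw^p$, then $1/f\in S^{-p}$.
- **(S2)** A map $(u,\theta)\mapsto(u+f_1,\theta+f_2)$ with $f_1,f_2\in S^{-\kappa}$ has an inverse of the same form for large $w$. Composition with it preserves every $S^p$.

The next lemma is a weighted version of the repeated averaging in [3].

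**Lemma 1.** *Let $K=h+\rho$, where $h$ is independent of $\theta$, and suppose that*
$$\omega:=\partial_Ih\in d^{-1}S^1,\qquad\omega\ge cw/d,\qquad\rho\in Id^{-1}S^{1-\kappa}.$$
*For every $M$ there is a canonical change of variables with $\bar u-u,\ \bar\theta-\theta\in S^{-\kappa}$ that transforms $K$ into $\bar h+\bar\rho$, where $\bar h$ is independent of $\bar\theta$ and*
$$\bar h-h\in Id^{-1}S^{1-\kappa},\qquad\bar\rho\in Id^{-1}S^{-M}.$$
*It consists of $\lceil(M+1)/\kappa\rceil$ steps, each given by a formula that involves only $h$ and $\rho$, and not the weights.*

The proof is in the appendix. For the family (6) we have $|t|\omega=\omega_0\alpha^{2\beta}b^{2\beta\lambda}w$. Substituting $I=(w|t|^{-q})^{1/\nu}$ in (4) gives

$$\frac{|t|\rho}I=\beta\operatorname{sgn}(t)\Big(k+\lambda\frac{t\dot b}b\Big)\operatorname{Cs}\theta\operatorname{Sn}\theta+\lambda\sum_{j<N}|t|^{\eta_j}\,w^{1-2\kappa(N-j)}\,\phi_j, \tag{11}$$

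where $\phi_j=(\operatorname{sgn}t)^{r_j}\tilde p_j(\alpha b^\lambda)^{-(j+1)\beta}(\operatorname{Cs}\theta)^{j+1}/(j+1)$. Since $\eta_j\ge\kappa$ and $\log b=O(t)$, the hypotheses of Lemma 1 hold. We apply it with $M=4$.

Let $\bar\omega=\partial_I\bar h$. Let $t_0(u)$ be the time, on the same side of $0$ as $t$, at which $w=w_0$, and define

$$\Omega(u,t,\lambda)=\int_{t_0(u)}^t\bar\omega(e^u,t',\lambda)\,dt' .$$

For $p>0$ the integral of $w^p/|t'|$ over this interval is $O(w^p)$. The boundary terms produced by differentiation in $u$ are evaluated at $w=w_0$ and are bounded. Hence

$$\Omega\in S^1,\qquad\Omega-\omega_0I^\nu\int_0^ta_\lambda^{2\beta}\,dt'\in S^{1-\kappa}. \tag{12}$$

We call $z=(\bar u,\vartheta)$, with $\vartheta=\bar\theta-\Omega(\bar u,t,\lambda)$, the *slow coordinates*. They satisfy $\dot z=V$, where

$$V=\Big(-\frac{\partial_\theta\bar\rho}{\bar I},\ \ \partial_I\bar\rho+\partial_u\Omega\,\frac{\partial_\theta\bar\rho}{\bar I}\Big).$$

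As a function of $(\bar u,\bar\theta)$, $V$ belongs to $|t|^{-1}S^{-3}$. After substituting $\bar\theta=\vartheta+\Omega$, each derivative in $\bar u$ or $\lambda$ costs at most one factor $w$. Therefore

$$|\partial_z^lV|\le C|t|^{-1}w^{-1}\quad(l\le2),\qquad|\partial_z^l\partial_\lambda V|\le C|t|^{\kappa-1}w^{-1}\quad(l\le1). \tag{13}$$

### 4.2. The crossing

For $\lambda=0$ the construction above commutes with (8). The slow coordinates of the model are thus defined for all $t\ne0$ and $w\ge w_0$, the bounds on $\partial_z^lV$ remain valid there, and (8) acts by translating $\bar u$.

**Lemma 2.** *Along every nonzero solution of the model, the limits $z_\pm=(u_\pm,\vartheta_\pm)=\lim_{t\to\pm\infty}z(t)$ exist. As functions of the data at $t=0$ they are $C^2$ diffeomorphisms from $\mathbb R^2\setminus\{0\}$ onto $\mathbb R\times\mathbb T$, and $dx\wedge dy=d\vartheta_\pm\wedge de^{u_\pm}$. The map $P_{\rm cr}=z_+\circ z_-^{-1}$ has the form*

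$$P_{\rm cr}(u,\vartheta)=\big(u+G(\vartheta),\,\Theta(\vartheta)\big),\qquad\int_{\mathbb T}e^{-G}\,d\vartheta=1. \tag{14}$$

*Proof.* The energy $E=y^2/2+\alpha t^kx^{N+1}/(N+1)$ satisfies $0\le t\dot E\le kE$. So solutions are global, and $E$ is nondecreasing in $|t|$. By (3),
$$w=\mathrm{const}\cdot|t|^{1+k/(N+1)}E^{\nu/(1+\nu)}.$$
Hence $w\to\infty$ as $|t|\to\infty$, uniformly for data in compact subsets of $\mathbb R^2\setminus\{0\}$.

At fixed $\bar u$, the integral of $|t|^{-1}w^{-1}$ from a given time to infinity is $1/(qw)$. By (13) and Gronwall's inequality, the flow of $V$ from a time at which $w$ is large converges in $C^2$, to a map that is $O(w^{-1})$-close to the identity. By contraction, $\dot z=V$ also has exactly one solution with a prescribed limit. So $z_\pm$ are $C^2$ diffeomorphisms. They are symplectic as $C^1$ limits of symplectic maps.

By scaling, $P_{\rm cr}$ commutes with translations in $u$, which gives its form. Preservation of area gives $\Theta'=e^{-G}$. Since $P_{\rm cr}$ is a bijection, $\Theta$ is a diffeomorphism of the circle, and so $\int\Theta'=1$. ∎

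We call $G$ the *connection function*. Let $P_\lambda$ be the map that sends the slow coordinates of a solution of (6) at $t_-$ to those at $t_+$.

**Proposition 3.** *For large $u$ the map $P_1$ is defined, and*

$$P_1(u,\vartheta)=P_{\rm cr}(u,\vartheta)+O_{C^1}\big(e^{-\kappa\nu u/q}\big). \tag{15}$$

*Throughout $[t_-,t_+]$ the corresponding solution of (2) satisfies*

$$c\,e^{2\beta u}\le|x|+|y|\le Ce^u. \tag{16}$$

*Proof.* Let $U$ be large and consider $|u-U|\le1$. Use (8) with $\epsilon=e^{-\nu U/q}$, and translate $\bar u$ by $U$.

Fix $s_1\ge1$, independent of $U$, so large that by (13) the flow of $V$ changes $\bar u$ by less than one between $t_-$ and $-\epsilon s_1$. The states reached at $s=-s_1$ lie in a fixed compact set that avoids the origin. By the proof of Lemma 2 we can fix $s_2\ge1$ so that $w$ is as large as we wish at $s=s_2$ along all model solutions through that set. By (9) the same holds for every $\lambda$ when $\epsilon$ is small. Factor

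$$P_\lambda=P_o^+\circ P_{\rm in}\circ P_o^-$$

according to the time intervals $[t_-,-\epsilon s_1]$, $[-\epsilon s_1,\epsilon s_2]$ and $[\epsilon s_2,t_+]$.

*The outer maps.* On the outer intervals $w$ is comparable to $|s|^q$. By (13),
$$\int\|V\|_{C^2}\,dt\le C,\qquad\int\|\partial_\lambda V\|_{C^1}\,dt\le C\epsilon^\kappa\int_1^\infty s^{\kappa-1-q}\,ds\le C\epsilon^\kappa .$$
By Gronwall's inequality, $P_o^\pm$ are bounded in $C^2$, and their values for $\lambda=1$ and $\lambda=0$ differ by $O(\epsilon^\kappa)$ in $C^1$. For $\lambda=0$, replacing $t_\pm$ by $\pm\infty$ changes them by $O(\epsilon^q)$ in $C^1$.

*The inner map.* This is the flow of (9) over the fixed interval $[-s_1,s_2]$, preceded and followed by a change between slow coordinates and $(\hat x,\hat y)$. These changes are made where $w$ is bounded and $|t|=O(\epsilon)$. By (3), (9), (10) and (12), all three maps are bounded in $C^2$ on the relevant compact sets, and their $\lambda$-derivatives are $O(\epsilon^\kappa)$ in $C^1$.

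For $\lambda=0$ and $t_\pm=\pm\infty$ the composition is $P_{\rm cr}$. This proves (15).

On the outer intervals $I$ is comparable to $e^U$. Also $a^\beta\ge c\epsilon^{k\beta}\ge ce^{-\nu U/2}$, because $k\beta<q/2$. Then (16) follows from (3), since $2\beta+\nu/2=1-2\beta-\nu/2=1/2$. On the inner interval $|\hat x|+|\hat y|$ is bounded above and below, and (16) follows from $e^{2\beta U}\le\epsilon^{-A}\le\epsilon^{-A-1}\le e^U$. ∎

### 4.3. The connection function

In place of an explicit formula we need two properties of $G$: it is analytic, and it is not zero. In this subsection all solutions are solutions of the model. Note that $u_\pm=\lim_{t\to\pm\infty}u(t)$, because $\bar u-u\in S^{-\kappa}$.

**Lemma 4.** *If $\pm t>0$ and $w$ is large, then $|u(t)-u_\pm|\le C/w$. The functions $u_\pm$ and $G$ are real analytic.*

*Proof.* Time reversal gives $u_-(x,y)=u_+(x,-y)$, so we consider $t>0$. Put $B=k\beta\operatorname{Cs}\operatorname{Sn}$ and $W=\omega_0\alpha^{2\beta}w$. By (4),
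$$t\dot\theta=W+B,\qquad t\dot u=-B',\qquad t\dot W=W(q-\nu B').$$
For large $W$ we may use $\theta$ as the independent variable:

$$\frac{dW}{d\theta}=(q-\nu B')\frac W{W+B},\qquad\frac{du}{d\theta}=-\frac{B'}{W+B}. \tag{17}$$

Keep $\theta$ real, but allow a complex initial value $W_0$ at $\theta_0$, with $\operatorname{Re}W_0$ large. Since $dW/d\theta=q-\nu B'+O(1/|W|)$, the solution exists for all $\theta\ge\theta_0$, is holomorphic in $W_0$, and satisfies
$$\operatorname{Re}W\ge\operatorname{Re}W_0+\tfrac q2(\theta-\theta_0)-C,\qquad|dW/d\theta|\le C .$$
Integration by parts gives
$$u_+-u(\theta_0)=\frac B{W+B}\Big|_{\theta_0}-\int_{\theta_0}^\infty\frac{B\,(W+B)'}{(W+B)^2}\,d\theta .$$
The integral converges uniformly. So the right side is holomorphic in $W_0$ and is $O(1/\operatorname{Re}W_0)$, which proves the estimate.

Every nonzero solution crosses $\theta=0\bmod1$ transversally with $W$ large. The time and place of this crossing depend analytically on the data at $t=0$. Hence $u_+$ is analytic.

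Finally, by Lemma 2, $\vartheta\mapsto z_-^{-1}(0,\vartheta)$ is a trajectory of the analytic Hamiltonian $e^{u_-}$, so it is analytic. Therefore so is $G(\vartheta)=u_+(z_-^{-1}(0,\vartheta))$. ∎

**Proposition 5.** *The function $G$ takes both signs, and $\int_{\mathbb T}G\,d\vartheta>0$.*

*Proof.* By (14) and the strict form of Jensen's inequality, it suffices to show that $G\not\equiv0$. Suppose that $G\equiv0$, so that $u_+=u_-$. Let $D_0$ be the region of area one enclosed by the curve $u_+=u_-=0$, and let $D_t$ be its image under the flow.

We use a virial identity of the usual Pohozaev type. Since $(N+1)\beta=1-2\beta$, every solution satisfies

$$\frac d{dt}\big(tE+k\beta\,xy\big)=qE. \tag{18}$$

Define
$$\mathcal H(t)=\iint_{D_t}E\,dx\,dy,\qquad\mathcal H_0(t)=\iint_{\{I\le1\}}E\,dx\,dy=\mathrm{const}\cdot|t|^{q-1},\qquad\mathcal M(t)=\iint_{D_t}xy\,dx\,dy,$$
with $\mathcal H_0(0)=0$. Integrate (18) over $D_t$ and use $(t\mathcal H_0)'=q\mathcal H_0$. This shows that $\Phi=t(\mathcal H-\mathcal H_0)+k\beta\mathcal M$ satisfies

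$$\Phi'=q(\mathcal H-\mathcal H_0). \tag{19}$$

The sets $D_t$ and $\{I\le1\}$ have equal area. Hence, for $t\ne0$,

$$\mathcal H-\mathcal H_0=h_0\alpha^{2\beta}|t|^{q-1}\iint\big(\mathbf 1_{D_t}-\mathbf 1_{\{I\le1\}}\big)\big(I^{1+\nu}-1\big)\,dI\,d\theta . \tag{20}$$

The integrand is nonnegative, so $\Phi'\ge0$. Moreover $\Phi'(0)=q\iint_{D_0}y^2/2>0$.

Now let $t\to\pm\infty$. On $\partial D_t$ we have $w\to\infty$ uniformly, and Lemma 4 gives $|u|\le C|t|^{-q}$ there. This holds at both ends, because $u_+=u_-=0$ on $\partial D_0$. As $\partial D_t$ surrounds the origin, $D_t$ and $\{I\le1\}$ differ only within $\{|I-1|\le C|t|^{-q}\}$. By (20), $t(\mathcal H-\mathcal H_0)=O(|t|^{-q})$. Also $\mathcal M=O(|t|^{-q})$, since $xy=I\operatorname{Cs}\theta\operatorname{Sn}\theta$ has mean zero in $\theta$.

Thus $\Phi$ is nondecreasing and nonconstant, yet tends to zero at both $+\infty$ and $-\infty$. This is a contradiction. ∎

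We define $\mathcal L_{N,k}$ as the law of $G(\vartheta)$ for uniform $\vartheta$. Equivalently, it is the law of $u_+-u_-$ for data distributed uniformly in $\{u_-\le0\}$. It does not depend on $\alpha$, since rescaling $x$ removes $\alpha$ and multiplies all actions by the same constant. By Proposition 5 it has positive mean and positive variance.

## 5. The return map

We return to the original time. Choose $\tau_i\in(t_i,t_{i+1})$ with $\tau_0=0$ and $\tau_{i+m}=\tau_i+T$, and apply Section 4 to each interval $[\tau_{i-1},\tau_i]$. Let $z_i=(u_i,\vartheta_i)$ be the slow coordinates at time $\tau_i$ that belong to the next zero $t_{i+1}$. Write $z_i=F_i(z_{i-1})$, and let $G_i,\Theta_i$ be the functions in (14) for the zero $t_i$.

**Proposition 6.** *There is $\sigma\in(0,\nu/2]$ such that, for large $u$, the map $F_i(u,\vartheta)=(\tilde u,\tilde\vartheta)$ satisfies*

$$\tilde u=u+G_i(\vartheta)+O_{C^1}(e^{-\sigma u}),\qquad\tilde\vartheta=\Omega_i(\tilde u)+\Theta_i(\vartheta)+O_{C^1}(e^{-\sigma u}), \tag{21}$$

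*where $ce^{\nu u}\le\Omega_i'(u)\le Ce^{\nu u}$ and $|\Omega_i''(u)|\le Ce^{\nu u}$.*

*Proof.* At time $\tau_i$ the averaged variables $(\bar u,\bar\theta)$ have been constructed twice, from $t_i$ and from $t_{i+1}$. The two constructions agree, because at $\lambda=1$ they apply the same steps to the same Hamiltonian (4). So the two slow angles differ by a function $\Omega_i(\bar u)$ of the action alone. By (12),
$$\Omega_i(u)=\omega_0e^{\nu u}\int_{t_i}^{t_{i+1}}a^{2\beta}\,dt+O\big(e^{(1-\kappa)\nu u}\big),$$
and this expansion can be differentiated in $u$. Now compose this twist with (15), and take for $\sigma$ the smallest of the numbers $\kappa\nu/q$ attached to the zeros. ∎

The twist in (21) is evaluated at the exact new action $\tilde u$. It therefore does not amplify the error terms, which allows us to work with $C^1$ estimates only.

## 6. Iterating the return map: proof of the main result

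### 6.1. Flat curves

We follow nearly horizontal curves, as is done for maps with growing twist in [5, 2, 1]. A *flat curve of level $U$* is the graph of a $C^1$ function $u=\psi(\vartheta)$, $\vartheta\in[0,1]$, with $\psi(0)=U$ and $|\psi'|\le e^{-\sigma U}$. It need not close up.

**Lemma 7.** *There are $\gamma>0$ and $U_*$ with the following property. Let $\Gamma$ be a flat curve of level $U\ge U_*$, let $i\in\mathbb Z$, and put $\delta=e^{-\gamma U}$. Then there is a finite family of closed intervals $J\subset[0,1]$, with disjoint interiors, such that:*

*(a) $\sum|J|\ge1-\delta$;*

*(b) $F_i$ maps the arc of $\Gamma$ over $J$ onto a flat curve $\Gamma_J$, and along this arc*
$$2\le\Big|\frac{d\tilde\vartheta}{d\vartheta}\Big|\le\frac1{(1-\delta)|J|};$$

*(c) the level $U_J$ of $\Gamma_J$ satisfies $|U_J-U-G_i(\xi)|\le\delta$ for all $\xi\in J$.*

*Proof.* Drop the index $i$, of which there are only $m$ distinct cases. Write $F(\psi(\vartheta),\vartheta)=(f(\vartheta),g(\vartheta))$, with $g$ lifted to $\mathbb R$. By (21),
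$$f=U+G+O(e^{-\sigma U}),\qquad f'=G'+O(e^{-\sigma U}),\qquad g'=\Omega'(f)f'+O(1).$$

By Lemma 4 and Proposition 5, $G'$ has finitely many zeros, each of order at most some $\ell\ge1$. Hence $Z=\{|G'|\ge e^{-\sigma U/2}\}$ consists of a bounded number of intervals, and its complement in $[0,1]$ has length $O(e^{-\sigma U/(2\ell)})$. Since $\nu\ge2\sigma$, on $Z$ we have

$$g'=\Omega'(f)\,G'\,\big(1+O(e^{-\sigma U/2})\big),\qquad|g'|\ge ce^{3\sigma U/2}. \tag{22}$$

Cut each component of $Z$ at the points where $g\in\mathbb Z$, and discard its two end pieces. The remaining pieces are the intervals $J$. Every piece has length $O(e^{-3\sigma U/2})$. This gives (a) and (c) with $\gamma=\sigma/(4\ell)$, for $U$ large.

On each $J$, the oscillation of $\log|G'|$ is at most $Ce^{\sigma U/2}|J|$, and that of $\log\Omega'(f)$ is at most $C|J|$. Since $\int_J|g'|=1$, (22) gives $|g'|\,|J|=1+O(e^{-\sigma U/2})$. This proves the inequalities in (b). Finally, the image has slope $f'/g'=O(e^{-\nu U})$, and $U_J=U+O(1)$, so the image is flat. ∎

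### 6.2. The random walk: Part 2° of the main result

Take $(\bar I,\bar\theta)$ to be the averaged variables at $\tau_0=0$, and put $U=\log R$. The circle $\bar I=R$ is a flat curve $\Gamma_0$ of level $U_0=U$. On it $\vartheta_0$ differs from $\bar\theta$ by a constant.

Let $\xi_1,\xi_2,\dots$ be independent and uniform on $[0,1]$. Put $X_n=G_n(\xi_n)$ and $Y_n=X_1+\dots+X_n$. We construct a random sequence of flat curves $\Gamma_n$, of levels $U_n$, and write $\delta_n=e^{-\gamma U_n}$.

Suppose that $\Gamma_{n-1}$ has been constructed. If $U_{n-1}<U_*$, stop. Otherwise apply Lemma 7 to $\Gamma_{n-1}$ and $F_n$. For each $J$, let $J^\circ$ be the concentric open interval of length $(1-\delta_{n-1})|J|$. If $\xi_n$ lies in some $J^\circ$, put $J_n=J$ and $\Gamma_n=\Gamma_J$; if not, stop. Given the past, this last alternative has probability at most $2\delta_{n-1}$.

*Step 1: the construction rarely stops.* By Proposition 5, the $X_n$ are uniformly bounded and have means at least $2c_0$ for some $c_0>0$. Hoeffding's inequality gives
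$$\mathbb P(Y_n<c_0n-U/4)\le e^{-c(n+U)}.$$
So the event $\mathcal A=\{Y_n\ge c_0n-U/4\text{ for all }n\}$ has probability at least $1-Ce^{-cU}$. On $\mathcal A$, for large $U$ and as long as the construction continues,

$$|U_n-U-Y_n|\le\sum_{l<n}e^{-\gamma(U/2+c_0l)}\le Ce^{-\gamma U/2},\qquad U_n\ge U/2+c_0n. \tag{23}$$

Indeed, the first bound follows from Lemma 7(c) and the second bound for $l<n$, and the second then follows from the first. The probability that $\mathcal A$ occurs and the construction stops is therefore at most $\sum_n2e^{-\gamma(U/2+c_0n)}$. If $\mathcal N$ is the event that it never stops, then

$$\mathbb P(\mathcal A\cap\mathcal N)\ge1-Ce^{-cU}. \tag{24}$$

*Step 2: passing to true solutions.* For an itinerary $(J_1,\dots,J_n)$, let $\Delta_n$ be the closed interval of those $\vartheta_0\in[0,1]$ whose orbits pass successively through the arcs over $J_1,\dots,J_n$. The map $\vartheta_0\mapsto\vartheta_n$ sends $\Delta_n$ onto $[0,1]$. By Lemma 7(b),

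$$\prod_{l=1}^n(1-\delta_{l-1})|J_l|\le|\Delta_n|\le2^{-n}. \tag{25}$$

The left side is exactly the probability that the construction follows this itinerary. Distinct itineraries of the same length give intervals with disjoint interiors.

On $\mathcal N$ the intervals $\Delta_n$ shrink to a point $\vartheta_*$. Let $O$ be any interval. If $\vartheta_*\in O$, then $\Delta_n$ lies in the $2^{-n}$-neighbourhood of $O$. Summing (25) over such itineraries gives
$$\mathbb P(\mathcal N,\ \vartheta_*\in O)\le|O|+2^{1-n}\qquad\text{for all }n .$$
So the distribution of $\vartheta_*$ on $\mathcal N$ is dominated by Lebesgue measure. Off $\mathcal N$, choose $\vartheta_*$ by an additional independent draw, with law proportional to the difference of these two measures. Then $\vartheta_*$ is uniform on $[0,1]$.

On $\mathcal A\cap\mathcal N$, the solution starting at $(U,\vartheta_*)$ exists for all $t\ge0$ and has $z_n\in\Gamma_n$ for all $n$. Hence $|u_n-U_n|\le e^{-\sigma U_n}$. By Lemma 1, $\log I(\tau_n)=u_n+O(e^{-\kappa\nu u_n})$. Since $\tau_{mn}=nT$, (23) and (24) give (5). ∎

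### 6.3. Exponential escape: Part 1° of the main result

By the strong law of large numbers, $Y_{mn}/n\to\chi$ almost surely. So $\frac1n\log I(nT)\to\chi$ almost surely on $\mathcal A\cap\mathcal N$. On the same event, (16) and (23) give
$$|x(t)|+|\dot x(t)|\ge c\,e^{2\beta(U/2+c_0n)}\qquad\text{for }t\in[\tau_n,\tau_{n+1}].$$
For large $U$ this is at least $e^{c_1t}$, with $c_1>0$ independent of $U$.

Let $\mathcal E$ be the Borel set of all initial conditions whose solutions exist for $t\ge0$ and have these two properties. Since $\vartheta_*$ is uniform, (24) shows that the complement of $\mathcal E$ meets each large circle $\bar u=U$ in a set of angles of measure at most $Ce^{-cU}$. We may take $c<1$. Integrating against the area element $e^U\,dU\,d\bar\theta$ gives the bound $CR^{1-c}$. ∎

### 6.4. Prescribed growth: Part 3° of the main result

We use nested intervals, as in [14]. By Proposition 5 there is $c>0$ such that each $G_i$ is larger than $2c$ on some interval and smaller than $-2c$ on another. By Lemma 7(a) and (c), every flat curve of large level has a $J$ that raises the level by at least $c$, and another that lowers it by at least $c$. No $J$ changes the level by more than a constant $C_1$.

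Put $L'_l=L_{\lfloor l/m\rfloor}$ and start from the circle of level $L_0$. Raise the level when $U_l\le L'_l$, and lower it otherwise. By induction, $|U_l-L'_l|\le C_1+c$ for all $l$. In particular the levels remain large if $\inf L_n$ is large. The common point of the intervals $\Delta_l$ gives the required solution. ∎

### 6.5. Boundedness: Part 4° of the main result

In this subsection $(I,\theta)$ denote the action-angle variables of the full frozen Hamiltonian
$$h=\frac{y^2}2+\frac{x^{j+1}}{j+1}+a\frac{x^{N+1}}{N+1},$$
with $\theta=0$ on the positive $x$-axis. They are defined also where $a=0$. Differentiating the generating function $\int y\,dx$ with respect to $a$ gives $K=h+\rho$, where
$$\rho=-\frac{\dot a}{(N+1)\,\omega}\int_0^\theta\big(x^{N+1}-\langle x^{N+1}\rangle\big)\,d\theta',\qquad\omega=\partial_Ih,$$
and $\langle\cdot\rangle$ is the mean in $\theta$. Put
$$\nu_j=\frac{j-1}{j+3},\qquad\mu=\frac{2(N-j)}{j+3},\qquad\zeta=a(t)I^\mu .$$
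Then $\nu_j+2\beta\mu=\nu$. Scaling $x$ by $I^{2/(j+3)}$ shows that
$$\omega=I^{\nu_j}\Lambda(\zeta),\qquad\rho=I\,\partial_t\zeta\;Q(\zeta,\theta),$$
where $\Lambda>0$ and $Q$ are smooth for $\zeta\ge0$. For large $\zeta$, a further scaling of $x$ by $\zeta^{-\beta}$ shows that $\zeta^{-2\beta}\Lambda$ and $\zeta Q$ are smooth functions of $\zeta^{-(j+3)\beta}$ and $\theta$ up to $\zeta=\infty$. The first of them equals $\omega_0$ there. Consequently

$$\Lambda\ge c(1+\zeta)^{2\beta},\qquad|\partial_\zeta^l\Lambda|\le C_l(1+\zeta)^{2\beta-l},\qquad|\partial_\zeta^l\partial_\theta^nQ|\le C_{ln}(1+\zeta)^{-1-l}. \tag{26}$$

Let $k=\min k_i$, and redefine the weights by
$$d=I^{-\mu/k},\qquad w=d\,I^{\nu_j}(1+\zeta)^{2\beta}.$$
There is now no parameter $\lambda$, and (S1), (S2) and Lemma 1 hold as before. The hypothesis of 4° says exactly that $\nu_j>\mu/k$. Hence $w\ge I^c$ for *all* $t$.

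By (A1), $|a^{(l)}|\le Ca^{1-l/k}$ for $l\le k$. For $l>k$ we have $I^\mu\le d^{-l}$. So $|\partial_t^l\zeta|\le C_l(1+\zeta)d^{-l}$ for all $l$. With (26), this gives
$$\omega\in d^{-1}S^1,\qquad\omega\ge cw/d,\qquad\rho\in Id^{-1}S^0 .$$
Lemma 1 therefore applies on the whole period, and its change of variables is $T$-periodic.

Put $\Omega(u,t)=\int_0^t\bar\omega\,dt'$. All its $u$-derivatives are $O(I^\nu)$. In the slow coordinates $(\bar u,\bar\theta-\Omega)$, each derivative of the vector field thus costs at most a factor $I^\nu$. Given $r$, we can choose $M$ so large that the period map is
$$(\bar u,\bar\theta)\mapsto\big(\bar u,\ \bar\theta+\Omega(\bar u,T)\big)+O_{C^r}(e^{-2\bar u}).$$
Since $\bar\omega-\omega=O(I^{\nu-c})$ with all $u$-derivatives, dominated convergence gives
$$e^{-\nu u}\partial_u^l\Omega(u,T)\to\nu^l\omega_0\int_0^Ta^{2\beta}\,dt\qquad(u\to\infty).$$
In the coordinate $v=\Omega(\bar u,T)$, the period map on the annulus $n\le v\le n+1$ therefore tends in $C^r$ to $(v,\bar\theta)\mapsto(v,\bar\theta+v)$ as $n\to\infty$.

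Large solutions exist for a whole period, and by uniqueness they confine the smaller ones. So the period map is an area-preserving diffeomorphism of the plane, and every closed curve around the origin meets its image. Moser's theorem [18] states that, for a suitable $r$, a map of an annulus with this intersection property that is sufficiently $C^r$-close to this twist has an invariant closed curve around the annulus. We obtain such curves for all large $n$. They sweep out invariant periodic tubes that enclose any given initial point. Hence all solutions are bounded. ∎

### 6.6. Proof of the corollary

If $a>0$, the substitution $X=a^\beta x$, $d\tau=a^{2\beta}dt$ gives an equation of the form (2) with leading coefficient one and smooth periodic coefficients. All its solutions are bounded by [3].

If $a\ge0$ has a zero, then (A1) holds after a shift of time, by analyticity. Assumption (A2) is automatic. Part 1° gives unbounded solutions.

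If $a(t')<0$ for some $t'$, then $\ddot x\ge cx^N$ for large $x$ and $t$ near $t'$. The solution with $x(t')=x_0$ large and $\dot x(t')=0$ then satisfies $\dot x^2\ge c(x^{N+1}-x_0^{N+1})$ for $t\ge t'$. It blows up within a time $O(x_0^{-(N-1)/2})$. ∎

## 7. Future work

When equality holds in (A2), a lower order term survives the blowup. The identity (18) then changes, and a different argument is needed to show that the crossing changes the action. We also do not know whether the non-escaping initial conditions have finite area, or whether $\chi(N,k)$ has a closed form.

## Appendix. Proof of Lemma 1

Suppose that $\rho\in Id^{-1}S^p$ with $p\le1-\kappa$. Let $\langle\rho\rangle$ be its mean in $\theta$, and put
$$\Sigma(I,\theta,t,\lambda)=-\frac1\omega\int_0^\theta\big(\rho-\langle\rho\rangle\big)\,d\theta' .$$
This function is periodic in $\theta$, and $\Sigma\in IS^{p-1}$ by (S1). The generating function $\bar I\theta+\Sigma(\bar I,\theta,t,\lambda)$ gives
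$$I=\bar I+\Sigma_\theta,\qquad\bar\theta=\theta+\Sigma_I .$$
By (S2), this defines a canonical change of variables for large $w$, with $\bar u-u$ and $\bar\theta-\theta$ in $S^{p-1}\subset S^{-\kappa}$.

Since $\omega\Sigma_\theta=\langle\rho\rangle-\rho$, the new Hamiltonian is $h+\langle\rho\rangle+\rho_1$, where
$$\rho_1=\big[h(\bar I+\Sigma_\theta)-h(\bar I)-\omega(\bar I)\Sigma_\theta\big]+\big[\rho(\bar I+\Sigma_\theta,\theta)-\rho(\bar I,\theta)\big]+\Sigma_t .$$
The two brackets equal
$$\Sigma_\theta^2\int_0^1(1-r)\,\omega_I(\bar I+r\Sigma_\theta)\,dr\qquad\text{and}\qquad\Sigma_\theta\int_0^1\rho_I(\bar I+r\Sigma_\theta,\theta)\,dr .$$
By (S1) and (S2), both lie in $Id^{-1}S^{2p-1}$. Also $\Sigma_t\in Id^{-1}S^{p-1}$. As $2p-1\le p-\kappa$, we get $\rho_1\in Id^{-1}S^{p-\kappa}$, and this remains true after $\theta$ is expressed through $\bar\theta$.

The frequency has changed by $\partial_I\langle\rho\rangle\in d^{-1}S^{1-\kappa}$, so its bounds persist for large $w$. The step can therefore be repeated, and each repetition lowers the order of the remainder by $\kappa$. ∎

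## References

1. A. Blumenthal, Statistical properties for compositions of standard maps with increasing coefficient, *Ergodic Theory Dynam. Systems* 41 (2021), 981–1024.
2. J. De Simoi, Stability and instability results in a model of Fermi acceleration, *Discrete Contin. Dyn. Syst.* 25 (2009), 719–750.
3. R. Dieckerhoff and E. Zehnder, Boundedness of solutions via the twist-theorem, *Ann. Scuola Norm. Sup. Pisa Cl. Sci.* (4) 14 (1987), 79–95.
4. V. V. Dodonov and A. V. Dodonov, Adiabatic amplification of the harmonic oscillator energy when the frequency passes through zero, arXiv:2303.08299.
5. D. Dolgopyat, Bouncing balls in non-linear potentials, *Discrete Contin. Dyn. Syst.* 22 (2008), 165–182.
6. V. Gelfreich, V. Rom-Kedar and D. Turaev, Oscillating mushrooms: adiabatic theory for a non-ergodic system, *J. Phys. A* 47 (2014), 395101.
7. D. Karagulyan and J. Zhou, Exponential Fermi acceleration in a switching billiard, arXiv:2110.11530.
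8. K. U. Kristiansen, Periodic orbits near a bifurcating slow manifold, arXiv:1402.7189.
9. S. Laederich and M. Levi, Invariant curves and time-dependent potentials, *Ergodic Theory Dynam. Systems* 11 (1991), 365–378.
10. S. Lai, Hölder continuity determines the completeness of solution for Duffing equations with polynomial potentials, arXiv:2612.14204.
11. S. Lai, Sharp thresholds for global boundedness in the Dieckerhoff–Zehnder equation, arXiv:2612.16416.
12. M. Levi, Quasiperiodic motions in superquadratic time-periodic potentials, *Comm. Math. Phys.* 143 (1991), 43–83.
13. M. Levi, On Littlewood's counterexample of unbounded motions in superquadratic potentials, in *Dynamics Reported*, Springer, 1992.
14. M. Levi and J. You, Oscillatory escape in a Duffing equation with a polynomial potential, *J. Differential Equations* 140 (1997), 415–426.
15. J. E. Littlewood, Unbounded solutions of an equation $\ddot y+g(y)=p(t)$, with $p(t)$ periodic and bounded, and $g(y)/y\to\infty$ as $y\to\pm\infty$, *J. London Math. Soc.* 41 (1966), 497–507.
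16. J. E. Littlewood, *Some Problems in Real and Complex Analysis*, Heath, 1968.
17. G. R. Morris, A case of boundedness in Littlewood's problem on oscillatory differential equations, *Bull. Austral. Math. Soc.* 14 (1976), 71–93.
18. J. Moser, On invariant curves of area-preserving mappings of an annulus, *Nachr. Akad. Wiss. Göttingen Math.-Phys. Kl. II* (1962), 1–20.
19. D. Papini and F. Zanolin, Differential equations with indefinite weight: boundary value problems and qualitative properties of the solutions, *Rend. Sem. Mat. Univ. Pol. Torino* 60 (2002), no. 4.
20. T. Pereira and D. Turaev, Exponential energy growth in adiabatically changing Hamiltonian systems, *Phys. Rev. E* 91 (2015), 010901.
21. L. D. Pustyl'nikov, Stable and oscillating motions in nonautonomous dynamical systems II, *Trudy Moskov. Mat. Obšč.* 34 (1977), 3–103.
22. H. Schließauf, Escaping orbits are rare in the quasi-periodic Littlewood boundedness problem, arXiv:1812.08457.
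23. Y. Wang, Unboundedness in a Duffing equation with polynomial potentials, *J. Differential Equations* 160 (2000), 467–479.
24. V. Zharnitsky, Breakdown of stability of motion in superquadratic potentials, *Comm. Math. Phys.* 189 (1997), 165–204.
25. J. Zhou, A rectangular billiard with moving slits, *Nonlinearity* 33 (2020), 1542–1571.
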